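\documentclass[a4paper,11pt]{article}

\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
{\theoremstyle{definition}\newtheorem{letterdef}[letterthm]{Definition}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bGhat}{\widehat{\mathbb{G}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cCtil}{\widetilde{\mathcal{C}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
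\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ot}{\otimes}
\newcommand{\bu}{\bullet}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\actson}{\curvearrowright}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\QAut}{\operatorname{QAut}}
\newcommand{\ev}{\operatorname{ev}}
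\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Quantum deformations of $p$-adic groups and\vspace{0.5ex}\\ a simple discrete quantum group with property (T)}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Let $F$ be a nonarchimedean local field. We prove that the Hecke algebra of $\SL_N(F)$ with respect to its first congruence subgroup $K$ is the fusion algebra of a unitary tensor category. The irreducible objects are the double cosets $KgK$, and the dimension of $KgK$ is the square root of $|KgK/K|$. These categories are nonarchimedean counterparts of the Drinfeld--Jimbo deformations. They have property~(T) when $N \geq 3$. They are not Morita equivalent with the category of a discrete or totally disconnected group, nor with that of a Drinfeld--Jimbo deformation. For $\SL_3(\Q_2)$, we construct a fiber functor. This gives an infinite, simple discrete quantum group with property~(T) that has only finite proper quantum subgroups and no nontrivial homomorphism to a discrete group.
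\end{abstract}

\section{Introduction and main results}

Semisimple Lie groups can be deformed into quantum groups. In operator algebraic terms, the basic object is the representation category of a Drinfeld--Jimbo deformation of $\SU(N)$. Its fusion algebra is the algebra of bi-invariant functions on the quantum version of $\SL_N(\C)$, see \cite{DFY14}, and for $N \geq 3$ this category has property~(T), see \cite{Ara18,PV15}. It is natural to ask for an analogue in which $\C$ is replaced by a $p$-adic field.

Several constructions attach quantum objects to totally disconnected groups. Arano and Vaes \cite{AV16} associated to a proper transitive action $G \actson I$ the unitary tensor category $\cC(G \actson I)$ of equivariant $\ell^\infty(I)$-bimodules of finite type. Vaes and Valvekens \cite{VV19} defined discrete quantum groups with property~(T) from groups acting simply transitively on $\widetilde{A}_2$-buildings. Rollier and Vaes \cite{RV22} placed both in a general theory, by constructing the locally compact quantum group $\QAut \Pi$ of a connected locally finite graph and the planar quantization of a finitely generated group. All these objects contain or cover the classical one: $\Aut \Pi$ is a closed subgroup of $\QAut \Pi$, and a quantization of $\Gamma$ maps onto $\Gamma$. One then has to decide case by case whether anything new was obtained.

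This question is most pressing for property~(T). The infinite discrete quantum groups with property~(T) that we know from the literature are of two kinds. Those of the first kind are built over an infinite Kazhdan group. They are the twists of \cite{Fim10}, the bicrossed products of \cite{FMP17,VV19} and the quantizations of \cite{VV19}. The second kind is represented by the dual of the quantum automorphism group of the Higman--Sims graph, whose representation category is that of a Drinfeld--Jimbo deformation of $\SO(5)$, see \cite{Kup97} and the introduction of \cite{RV22}.

In this paper, we deform $\SL_N(F)$ for every $N$ and every nonarchimedean local field $F$. From the deformation of $\SL_3(\Q_2)$, we obtain a discrete quantum group with property~(T) that is of neither kind.

To state the results, we fix some terminology. A \emph{unitary tensor category} is a rigid C$^*$-tensor category with irreducible unit, closed under direct sums and subobjects, see \cite{NT13}. We denote its dimension function by $d$. It is a \emph{fusion category} if it has finitely many irreducible objects. Two unitary tensor categories are \emph{Morita equivalent} if they are the diagonal corners of a connected unitary $2$-category. When $K$ is a compact open subgroup of a unimodular group $G$, we give $K$ measure $1$ and denote by $\cH(G,K)$ the \emph{Hecke algebra}, i.e.\ the convolution $*$-algebra of compactly supported $K$-bi-invariant functions. For $\ga \in K \backslash G / K$, we denote by $T_\ga \in \cH(G,K)$ the indicator function of $\ga$ and we write $n(\ga) = |\ga/K|$.

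\begin{letterthm}\label{thm.main}
Let $F$ be a nonarchimedean local field with ring of integers $\fo$ and residue field $\F_q$. Let $N \geq 2$, let $G$ be $\GL_N(F)$ or $\SL_N(F)$, and let $K \subset G$ be the subgroup of matrices over $\fo$ that reduce to the identity matrix over $\F_q$.

There exists a unitary tensor category whose irreducible objects $X_\ga$ are indexed by the double cosets $\ga \in K \backslash G / K$, in such a way that
$$X_\ga \mapsto n(\ga)^{-1/2} \, T_\ga$$
is a $*$-isomorphism of its fusion algebra onto $\cH(G,K)$. We have $d(X_\ga) = n(\ga)^{1/2}$.
\end{letterthm}

\begin{letterdef}
We denote by $\cC_N(F)$ the category constructed in the proof of Theorem \ref{thm.main} for $G = \SL_N(F)$.
\end{letterdef}

In the classical category $\cC(G \actson G/K)$, every double coset $\ga$ carries infinitely many irreducible objects, and their dimensions are multiples of $n(\ga)$. So $\cC_N(F)$ is a kind of square root of the classical category. The next result says that it keeps the rigidity of $\SL_N(F)$, but does not come from a group.

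\begin{letterthm}\label{thm.rigid}
Let $F$ be a nonarchimedean local field and $N \geq 2$.
\begin{enumerate}
\item If $N \geq 3$, then $\cC_N(F)$ has property~(T) in the sense of \cite{PV15}.
\item Every proper full tensor subcategory of $\cC_N(F)$ is a fusion category.
\item The category $\cC_N(F)$ is not Morita equivalent with any of the following: the category of $\Gamma$-graded Hilbert spaces for a discrete group $\Gamma$, twisted by any $3$-cocycle; the category $\cC(H \actson H/L)$ for a locally compact group $H$ with compact open subgroup $L$; the representation category of a Drinfeld--Jimbo deformation of a compact connected semisimple Lie group.
\end{enumerate}
\end{letterthm}

Here, full tensor subcategories are understood to be closed under subobjects and conjugates. To get a quantum group out of $\cC_N(F)$, one needs a fiber functor. We construct one when $N = 3$ and $q = 2$, using the isomorphism $\GL_3(\F_2) \cong \PSL_2(\F_7)$.

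\begin{letterthm}\label{thm.quantum-group}
Assume that $F$ has residue field $\F_2$, for instance $F = \Q_2$. There exists a compact quantum group $\bG$ of Kac type with $\Rep \bG \cong \cC_3(F)$. In particular, the fusion algebra of $\bG$ is $\cH(\SL_3(F),K)$, and the dimensions of its irreducible representations are powers of $2$. The discrete dual $\bGhat$ has the following properties.
\begin{enumerate}
\item It is infinite and has property~(T).
\item All its proper quantum subgroups are finite. It is simple: $\C 1$ and $\cO(\bG)$ are the only normal Hopf $*$-subalgebras of $\cO(\bG)$.
\item For every discrete group $\Gamma$, the only Hopf $*$-algebra homomorphism $\cO(\bG) \to \C[\Gamma]$ is the one given by the counit.
\end{enumerate}
\end{letterthm}

By statement 3, $\bGhat$ is not a quantization of any nontrivial group in the sense of \cite{RV22}. By Theorem \ref{thm.rigid}, $\bG$ is not monoidally equivalent with a compact bicrossed product or with a Drinfeld--Jimbo deformation. The Drinfeld double of $\bG$ is an algebraic quantum group containing $\bG$ as a compact open quantum subgroup, and the Hecke algebra of this pair is that of $(\SL_3(F),K)$. One may thus regard it as a quantum $\SL_3(\Q_2)$.

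We prove Theorem \ref{thm.main} in Section \ref{sec.construction}. Inside $\cC(G \actson G/K)$, we single out one line bundle $e_\ga$ on every double coset, and we discard all other summands from their tensor products. The two bracketings of a triple product then become different subobjects, and we take as associator the polar part of the projection of one onto the other. The key point is that, for a sufficient supply of quadruples, the five projections of the pentagon lie in the algebra of a finite Heisenberg group. There the pentagon identity can be verified directly. Theorem \ref{thm.rigid} is proven in Section \ref{sec.rigid} and Theorem \ref{thm.quantum-group} in Section \ref{sec.fiber}.

Several ingredients have well known ancestors. Normalizing the projection between two polarizations is the usual construction of the intertwiners in the Weil representation, see \cite{LV80}. Our generators implement the Fourier dualities of \cite{TY98,Nai07}. Defining a category as the commutant of a connection is Ocneanu's method \cite{Ocn88}. We were guided by the analogy between fusion categories and Manin pairs in \cite{DGNO10}, see Remark \ref{rem.manin}. The proof of property~(T) uses the angle method of \cite{DJ02}. The gluing of fiber functors is a version of Tits' amalgam theorem, and a related result for geometric affine Hecke categories is proven in \cite{TT20}.

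\section{\boldmath A unitary tensor category associated with $\GL_N(F)$}\label{sec.construction}

From now on, $\varpi$ is a uniformizer of $F$, $G = \GL_N(F)$, $K = 1 + \varpi M_N(\fo)$ and $Q = \GL_N(\F_q)$. We fix a nontrivial additive character $\psi$ of $\F_q$ and also view it as a character of $\fo$.

\subsection{Framed lattices and affine roots}

For a lattice $\La \subset F^N$, we denote by $G_\La$ its stabilizer in $G$ and we put $K_\La = 1 + \varpi \End(\La)$, which is a normal subgroup of $G_\La$. A \emph{framed lattice} $x$ is a lattice $\La_x$ together with a basis of $\La_x/\varpi\La_x$. The set $I$ of framed lattices is identified with $G/K$. The stabilizer of $x$ is $K_x = K_{\La_x}$, and we write $K_{xy} = K_x \cap K_y$, and so on. The group $Q$ acts on $I$ on the right by changing the frame.

The \emph{type} $[x,y]$ of a pair $(x,y) \in I \times I$ is its $G$-orbit. We identify the type of $(gK,g'K)$ with $Kg^{-1}g'K$. If $\ga = [x,y]$, we write $\overline{\ga} = [y,x]$, and we have $n(\ga) = [K_x : K_{xy}]$. For $h \in Q$, the type $[x,xh]$ is again denoted by $h$. In particular, $1 = [x,x]$.

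We call two lattices \emph{adjacent}, and write $\La \sim \La'$, if $\varpi \La \subset \varpi^m \La' \subset \La$ for some $m \in \Z$. Homothetic lattices are thus adjacent. A \emph{simplex} is a finite set of pairwise adjacent lattices. A basis $(v_i)$ of $F^N$ \emph{splits} $\La$ if $\La = \bigoplus_i \varpi^{\lambda_i} \fo v_i$ for certain integers $\lambda_i = \lambda_i(\La)$. We use the standard fact that any two simplices of the Bruhat--Tits building lie in an apartment, i.e.\ are split by a common basis, see \cite[Section 6.9]{AB08}.

Fix a basis, with matrix units $E_{ij}$. A \emph{root} is a triple $r = (i,j,m)$ with $i \neq j$ and $m \in \Z$. For $c \in \fo$ and a split lattice $\La$, we put
$$u_r(c) = 1 + c \varpi^m E_{ij} \; , \quad r^* = (j,i,1-m) \; , \quad R(\La) = \{(i,j,m) \mid m > \lambda_i(\La) - \lambda_j(\La)\} \; .$$
Then $u_r(1) \in K_\La$ iff $r \in R(\La)$, while $u_r(1) \in G_\La$ iff $m \geq \lambda_i(\La) - \lambda_j(\La)$. The construction rests on the following self-duality of $K_\La$:
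\begin{equation}\label{eq.self-dual}
\text{for every root $r$, exactly one of $r$ and $r^*$ belongs to $R(\La)$.}
\end{equation}

\begin{lemma}\label{lem.roots}
Let $\La,\La',\La''$ be split by the given basis and put $R = (R(\La') \cap R(\La'')) \setminus R(\La)$.
\begin{enumerate}
\item The index of $K_\La \cap K_{\La'} \cap K_{\La''}$ in $K_{\La'} \cap K_{\La''}$ equals $q^{|R|}$.
\item Assume that $\La \sim \La'$. Then $K_{\La'} \subset G_\La$. The image of $K_{\La'} \cap K_{\La''}$ in $G_\La/K_\La$ is the direct sum, over $r \in R$, of the images of $u_r(\fo)$, each of which is a copy of $\F_q$. It equals the intersection of the images of $K_{\La'}$ and $K_{\La''} \cap G_\La$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ The group $K_\La$ consists of the matrices with diagonal entries in $1 + \varpi\fo$ and $ij$-entry in $\varpi^{\lambda_i - \lambda_j + 1}\fo$ for $i \neq j$. On such a group, the additive Haar measure is also a multiplicative one. So the index can be computed entry by entry.

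2.\ After rescaling the basis and $\La'$, we may assume that $\lambda(\La) = 0$ and $\lambda(\La') \in \{0,1\}^N$. Then $K_{\La'} \subset \GL_N(\fo)$, and its reduction is $1$ plus the span of the $E_{ij}$ with $\lambda_i(\La') = 0$ and $\lambda_j(\La') = 1$. The product of any two of these matrix units is zero, and the corresponding roots $(i,j,0)$ form $R(\La') \setminus R(\La)$. The reduction of an element of $K_{\La''} \cap G_\La$ has zero $ij$-entry unless $i = j$ or $(i,j,0) \in R(\La'')$. All statements follow.
\end{proof}

Taking $\La' = \La''$, we find that
\begin{equation}\label{eq.n}
n(\ga) = q^{\sum_{i<j} |\lambda_i - \lambda_j|} \quad\text{if}\quad \ga \subset \GL_N(\fo) \operatorname{diag}(\varpi^{\lambda_1},\ldots,\varpi^{\lambda_N}) \GL_N(\fo) \; .
\end{equation}

We call a type $[x,y]$ \emph{short} if $\La_x \sim \La_y$. A pair of short types $([x,y],[y,z])$ is called \emph{flat} if also $\La_x \sim \La_z$. This only depends on the two types, because $K_y$ fixes $\La_x$ and $\La_z$.

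\subsection{Equivariant line bundles and a truncated tensor product}

Let $a$ be an endomorphism of an $\fo$-module $V$ of finite length. Choose an $a$-stable filtration whose quotients are killed by $\varpi$, and denote by $\tr(a \mid V) \in \F_q$ the sum of the traces of $a$ on these quotients. By the Jordan--H\"older theorem, this does not depend on the filtration and is additive in exact sequences. Using the filtration $(\varpi^j V)_j$, we see that it is additive in $a$ and vanishes on $\varpi \End(V)$.

For lattices $\La,\La'$ and $1 + \varpi a \in K_\La \cap K_{\La'}$, we define
$$\chi_{\La,\La'}(1+\varpi a) = \psi\bigl( \tr(a \mid \La/L) - \tr(a \mid \La'/L) \bigr) \; ,$$
where $L$ is any $a$-stable lattice in $\La \cap \La'$. By the previous paragraph, $\chi_{\La,\La'}$ is a well-defined continuous character of $K_\La \cap K_{\La'}$. This family of characters is $G$-equivariant and satisfies
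\begin{equation}\label{eq.cocycle}
\chi_{\La,\La'} \, \chi_{\La',\La''} = \chi_{\La,\La''} \quad\text{on $K_\La \cap K_{\La'} \cap K_{\La''}$.}
\end{equation}
In a basis that splits $\La$ and $\La'$, each term $a_{ij}E_{ij}$ of $a$ preserves both lattices, and it is nilpotent if $i \neq j$. Therefore,
\begin{equation}\label{eq.chi}
\chi_{\La,\La'}(1+\varpi a) = \psi\Bigl( \sum_i (\lambda_i(\La') - \lambda_i(\La)) \, a_{ii} \Bigr) \; .
\end{equation}
For $x,y \in I$, we write $\chi_{xy} = \chi_{\La_x,\La_y}$. This character does not depend on the frames.

We recall the unitary tensor category $\cC(G \actson I)$ of \cite{AV16}, see also \cite[Section 2.2]{RV22}. An object $E$ is a $G$-equivariant bundle of finite dimensional Hilbert spaces $E(x,y)$ over $I \times I$, supported on finitely many types. Morphisms are equivariant bundle maps, and $(E \ot E')(x,z) = \bigoplus_y E(x,y) \ot E'(y,z)$. We treat this category as strict. We write $\Mor(E,E')$ for the morphisms from $E$ to $E'$.

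\begin{definition}
For every type $\ga$, we denote by $e_\ga$ the equivariant line bundle supported on $\ga$ for which $K_{xy}$ acts on $e_\ga(x,y)$ by $\chi_{xy}$. For $h \in Q$, we take for $e_h$ the trivial line bundle. We denote by $\cM$ the full C$^*$-subcategory of finite direct sums of the $e_\ga$.

For $E \in \cC(G \actson I)$, we denote by $P_E \in \End(E)$ the projection onto the largest subobject that belongs to $\cM$. For $A,B \in \cM$, we define $A \bu B \in \cM$ as the range of $P_{A \ot B}$.
\end{definition}

On $E(x,y)$, the projection $P_E$ is the integral of $\overline{\chi_{xy}(k)} \, k$ over $K_{xy}$, with respect to the Haar probability measure. It is natural in $E$. So $\bu$ is a $*$-functor in each variable, and $e_1$ is a unit for $\bu$. Note that $e_{\overline{\ga}}$ is the conjugate of $e_\ga$ in $\cC(G \actson I)$. We write $\tau_\ga = n(\ga)^{-1/2} T_\ga$.

\begin{lemma}\label{lem.fusion}
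\begin{enumerate}
\item The irreducible summands of $e_{[x,y]} \bu e_{[y,z]}$ are the $e_{[x,kz]}$ with $k \in K_y$.
\item If $b$ is short and $\ga$ is any type, then $e_\ga \bu e_b$ is multiplicity free, and $\tau_\ga \tau_b$ is the sum of the $\tau_\delta$ with $e_\delta \subset e_\ga \bu e_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ An element of $\Mor(e_\delta,e_\ga \ot e_{\ga'})$ is an invariant section of $e_\ga(x,y) \ot e_{\ga'}(y,z) \ot \overline{e_\delta(x,z)}$ over the triples $(x,y,z)$ having these three types. By \eqref{eq.cocycle}, the stabilizer of a triple acts trivially on its line. So the dimension of this space is the number of $G$-orbits of such triples.

2.\ Let $(x,y,z)$ and $(x,y,z')$ have the same three types $\ga,b,\delta$. Then $z' \in K_y z \cap K_x z$. Since $\La_y \sim \La_z$, the three lattices are split by a common basis, and Lemma \ref{lem.roots}.2 gives $z' \in K_{xy} z$. So there is only one orbit, and the multiplicity of $e_\delta$ is one.

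It also follows that the coefficient of $T_\delta$ in $T_\ga T_b$ equals $[K_{xz} : K_{xyz}]$. Denote by $s(x,y)$ the number of pairs $\{r,r^*\}$ on which $R(\La_x)$ and $R(\La_y)$ differ. By \eqref{eq.self-dual} and Lemma \ref{lem.roots}.1, we have $n([x,y]) = q^{s(x,y)}$. For the same reason, $\log_q [K_{xz} : K_{xyz}]$ is the number of pairs on which $R(\La_y)$ differs from both $R(\La_x)$ and $R(\La_z)$. This number is $\frac{1}{2}(s(x,y) + s(y,z) - s(x,z))$. So the coefficient equals $(n(\ga) n(b)/n(\delta))^{1/2}$, as required.
\end{proof}

\subsection{The pentagon identity}

Let $A,B,C \in \cM$. Both $(A \bu B) \bu C$ and $A \bu (B \bu C)$ are subobjects of $A \ot B \ot C$. Denote the corresponding projections by $p$ and $p'$. We define
$$\phi_{A,B,C} : (A \bu B) \bu C \to A \bu (B \bu C)$$
as the partial isometry in the polar decomposition of $p'p$, in the finite dimensional C$^*$-algebra $\End(A \ot B \ot C)$. Since $p$ and $p'$ are natural in $A,B,C$, the same holds for $\phi$.

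\begin{proposition}\label{prop.pentagon}
Let $a,b,b'$ be short types such that $(b,b')$ is flat, and let $M \in \cM$. Then
$$(1 \bu \phi_{M,e_b,e_{b'}}) \; \phi_{e_a, M \bu e_b, e_{b'}} \; (\phi_{e_a,M,e_b} \bu 1) = \phi_{e_a,M,e_b \bu e_{b'}} \; \phi_{e_a \bu M, e_b, e_{b'}} \; ,$$
and all five maps are unitary. In particular, taking $b' = 1$ or $a = 1$, the maps $\phi_{e_a,M,e_b}$ and $\phi_{M,e_b,e_{b'}}$ are unitary.
\end{proposition}

\begin{proof}
We may assume that $M$ is irreducible. Write $E = e_a \ot M \ot e_b \ot e_{b'}$. Each of the five bracketings $T$ of the truncated product defines a projection $p_T \leq P_E$ in $\End(E)$. The five maps in the statement are the polar parts of the corresponding products $p_{T'} p_T$. For three of them, this holds by definition. For the other two, it holds because $f \mapsto P_E(f \ot 1)$ and $f \mapsto P_E(1 \ot f)$ are $*$-homomorphisms.

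So it suffices to prove the following claim. For every type $\ga$, the Hilbert space $\Mor(e_\ga,E)$ is an orthogonal sum of subspaces invariant under all $p_T$, on each of which there are numbers $c_{T,T'} = c_{T',T} > 0$, with $c_{T,T} = 1$, such that
\begin{equation}\label{eq.claim}
w_{T,T'} := c_{T,T'} \, p_T \, p_{T'} \quad\text{satisfy}\quad w_{T,T'} \, w_{T',T''} = w_{T,T''} \quad\text{for all $T,T',T''$.}
\end{equation}

\emph{Step 1: sections over pentagons.} The space $\Mor(e_\ga,E)$ consists of the $G$-invariant sections of the line bundle
\begin{equation}\label{eq.line}
e_a(x_0,x_1) \ot M(x_1,x_2) \ot e_b(x_2,x_3) \ot e_{b'}(x_3,x_4) \ot \overline{e_\ga(x_0,x_4)}
\end{equation}
over the set of pentagons $(x_0,\ldots,x_4)$ whose sides have the prescribed types. We index the vertices by $\Z/5\Z$. We decompose this space according to the $G$-orbit of the underlying tuple of lattices, and we fix one such tuple $(\La_0,\ldots,\La_4)$. Write $G_v$, $K_v$ and $\chi_{vw}$ for the corresponding groups and characters. Let $\cV$ be the space of all sections of \eqref{eq.line} over the finitely many pentagons with these lattices. The summand that we are considering is then $\cV^S$, where $S = \bigcap_v G_v$.

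The sets $\{\La_0,\La_1\}$ and $\{\La_2,\La_3,\La_4\}$ are simplices. So we can fix a basis that splits all five lattices. Also, every $\La_v$ is adjacent to $\La_{v-1}$ or to $\La_{v+1}$, so that $K_{v-1} \cap K_{v+1} \subset G_v$.

For $k \in K_{v-1} \cap K_{v+1}$, define the unitary $t_v(k)$ on $\cV$ as follows. We replace $x_v$ by $k x_v$, we act by $k$ on the two factors of \eqref{eq.line} that involve $x_v$, and we multiply by $\overline{\chi_{v-1,v+1}(k)}$. Then $t_v$ is a representation. By \eqref{eq.cocycle}, it is trivial on $K_{v-1} \cap K_v \cap K_{v+1}$. Denote by $\pi_v$ the projection onto its invariant vectors.

Truncating the product of the factors between the vertices $i$ and $j$ amounts to averaging, over $k \in K_i \cap K_j$, the action of $\overline{\chi_{ij}(k)} \, k$ on that part of the pentagon. For $(i,j) = (0,2), (1,3), (2,4)$, this gives $\pi_1,\pi_2,\pi_3$. On $G$-invariant sections, acting by $k$ on one side of a diagonal is the same as acting by $k^{-1}$ on the other side. So for $(i,j) = (0,3), (1,4)$, we find the restrictions of $\pi_4,\pi_0$ to $\cV^S$. We conclude that the five bracketings correspond to the five sets $T = \{v,v+2\}$, and that $p_T = \pi_v \pi_{v+2}$ on $\cV^S$.

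\emph{Step 2: Heisenberg relations.} The representations $t_v$ and $t_{v+2}$ commute, because they act on different factors. Let $w = v+1$, $k \in K_{v-1} \cap K_w$ and $l \in K_v \cap K_{w+1}$. Since $k,l \in G_v \cap G_w$, the commutator $[k,l] = klk^{-1}l^{-1}$ belongs to $K_v \cap K_w$. The operators $t_v(k) t_w(l)$ and $t_w(l) t_v(k)$ move the pentagons in the same way. They only differ on the factor of the side $(v,w)$, where they act by $kl$ and by $lk$. Thus,
\begin{equation}\label{eq.commutator}
t_v(k) \, t_w(l) = \chi_{vw}([k,l]) \; t_w(l) \, t_v(k) \; .
\end{equation}

For a root $r$, put $J(r) = \{v \mid r \in R(\La_v)\}$. By \eqref{eq.self-dual}, $J(r^*)$ is the complement of $J(r)$. We call $v$ an \emph{ear} of $r$ if $v \notin J(r)$ and $v \pm 1 \in J(r)$. In that case, we write $t_v(r,c) = t_v(u_r(c))$. By Lemma \ref{lem.roots}.2, this only depends on the image of $c$ in $\F_q$, the image of $t_v$ is abelian, and
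\begin{equation}\label{eq.pi}
\pi_v = \prod_{r \text{ having $v$ as an ear}} \; \frac{1}{q} \sum_{c \in \F_q} t_v(r,c) \; .
\end{equation}
Let $v$ be an ear of $r = (i,j,m)$ and let $w = v+1$ be an ear of $r' = (i',j',m')$. We prove that
\begin{equation}\label{eq.weyl}
t_v(r,c) \, t_w(r',c') = \begin{cases} \psi(-cc') \; t_w(r',c') \, t_v(r,c) &\quad\text{if $r' = r^*$,}\\ t_w(r',c') \, t_v(r,c) &\quad\text{otherwise.}\end{cases}
\end{equation}
If $(i',j') \neq (j,i)$, all diagonal entries of $[u_r(c),u_{r'}(c')]$ are $1$, and we conclude by \eqref{eq.chi} and \eqref{eq.commutator}. Assume that $(i',j') = (j,i)$ and write $d_v = \lambda_i(\La_v) - \lambda_j(\La_v)$. Since $u_r(1) \in G_v \setminus K_v$, we have $m = d_v$. Similarly, $m' = -d_w$. Since $r \in R(\La_w)$, we get that $m+m' = d_v - d_w \geq 1$. Put $y = cc'\varpi^{m+m'}$. The commutator has $ii$-entry $1+y+y^2$ and $jj$-entry $1-y$, and its other diagonal entries are $1$. By \eqref{eq.chi}, the value of $\chi_{vw}$ on it is $1$ if $m+m' \geq 2$, and is $\psi((d_w - d_v)cc') = \psi(-cc')$ if $m+m' = 1$. So \eqref{eq.weyl} holds.

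\emph{Step 3: reduction to independent Weyl pairs.} A root $r$ that has an ear is of one of the following kinds, for some $w \in \Z/5\Z$.
\begin{itemize}
\item[(i)] The complement of $J(r)$ is $\{w\}$. Then $w$ is the only ear of $r$, and $r^*$ has no ear.
\item[(ii)] The complement of $J(r)$ is $\{w-1,w+1\}$. Then $w-1$ and $w+1$ are the ears of $r$.
\item[(iii)] $J(r) = \{w-1,w+1\}$. Then $w$ is the only ear of $r$.
\end{itemize}
The involution $r \mapsto r^*$ exchanges (ii) and (iii). Consider the operators $t_w(r,c)$ for $r$ of kind (i) and the operators $t_{w-1}(r,c) \, t_{w+1}(r,c)$ for $r$ of kind (ii). By \eqref{eq.weyl}, they commute with all the $t_v$. In case (ii), this is because the two factors commute with $t_w(r^*,c')$ up to opposite phases. So the space $\cV_0$ of their common fixed vectors is invariant under all the $t_v$.

In both cases, $u_r(c) \in S$. By \eqref{eq.chi}, every character $\chi_{vv'}$ that is defined on $u_r(c)$ takes the value $1$ there. So the above operator is precisely the action of $u_r(c) \in S$ on $\cV$. It follows that $\cV^S \subset \cV_0$.

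We now work on $\cV_0$. The roots of kind (i) do not contribute to \eqref{eq.pi}. For $r$ of kind (ii) or (iii), the projection $f_r = q^{-1} \sum_c t_v(r,c)$ does not depend on the choice of the ear $v$. By \eqref{eq.weyl}, $f_r$ commutes with $f_{r'}$ when $r' \neq r^*$, while
$$f_r \, f_{r^*} \, f_r = q^{-1} f_r \; .$$
So for each such pair $\{r,r^*\}$, the operators $f_r$, $q^{1/2} f_r f_{r^*}$, $q^{1/2} f_{r^*} f_r$ and $f_{r^*}$ satisfy the relations in \eqref{eq.claim}, with index set $\{r,r^*\}$.

Every set $T = \{v,v+2\}$ either contains $w$ or meets $\{w-1,w+1\}$, and it does not do both. So by \eqref{eq.pi}, $\pi_v \pi_{v+2}$ is a product that contains exactly one of $f_r$ and $f_{r^*}$ from each pair. Since different pairs commute, \eqref{eq.claim} holds with $c_{T,T'} = q^{\nu/2}$, where $\nu$ is the number of pairs at which $T$ and $T'$ make a different choice. Restricting to $\cV^S$ proves the claim.
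\end{proof}

\subsection{Construction of the category}

Proposition \ref{prop.pentagon} does not cover all quadruples of objects. We therefore do not define the tensor structure on $\cM$ directly, but use endofunctors of $\cM$.

Denote by $\cE$ the following category. An object is a linear $*$-functor $Y : \cM \to \cM$ together with unitaries
$$\theta^Y_{a,M} : Y(e_a \bu M) \to e_a \bu Y(M) \; ,$$
defined for all short types $a$ and natural in $M \in \cM$. A morphism from $Y$ to $Y'$ is a natural transformation $\eta$ satisfying $(1 \bu \eta_M) \theta^Y_{a,M} = \theta^{Y'}_{a,M} \eta_{e_a \bu M}$. We define $Y \ot Y'$ as the functor $Y' \circ Y$ with the unitaries $\theta^{Y'}_{a,Y(M)} Y'(\theta^Y_{a,M})$. Then $\cE$ is a strict tensor $*$-category with direct sums and subobjects. We define the $*$-functor $\ev : \cE \to \cM$ by $\ev(Y) = Y(e_1)$.

By Proposition \ref{prop.pentagon}, every short type $b$ gives an object $X_b \in \cE$, with
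$$X_b(M) = M \bu e_b \quad\text{and}\quad \theta_{a,M} = \phi_{e_a,M,e_b} \; .$$
Note that $X_1$ is the unit and that $\ev(Y \ot X_b) = \ev(Y) \bu e_b$.

\begin{lemma}\label{lem.generators}
\begin{enumerate}
\item The functor $\ev$ is faithful. So $\cE$ is a C$^*$-tensor category with finite dimensional morphism spaces, and $Y$ is irreducible whenever $\ev(Y)$ is.
\item If $(b,b')$ is flat, then $X_b \ot X_{b'}$ is the direct sum of the $X_c$ with $e_c \subset e_b \bu e_{b'}$.
\item For every short type $b$, the object $X_{\overline{b}}$ is conjugate to $X_b$, and $d(X_b)^2 = n(b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ If $\eta_M = 0$, then $\eta$ vanishes on all summands of $e_a \bu M$. Any two framed lattices are joined by a path whose steps are short. So by Lemma \ref{lem.fusion}.1, $\eta_{e_1} = 0$ implies that $\eta = 0$.

2.\ These types $c$ are short. So $M \mapsto M \bu (e_b \bu e_{b'})$, with the unitaries $\phi_{e_a,M,e_b \bu e_{b'}}$, is the direct sum of the $X_c$. Proposition \ref{prop.pentagon} says precisely that $(\phi_{M,e_b,e_{b'}})_M$ is a unitary morphism from $X_b \ot X_{b'}$ to this object.

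3.\ The pairs $(b,\overline{b})$ and $(\overline{b},b)$ are flat. Choose isometries $\si : e_1 \to e_b \bu e_{\overline{b}}$ and $\si' : e_1 \to e_{\overline{b}} \bu e_b$. By 2, they define isometries $s : X_1 \to X_b \ot X_{\overline{b}}$ and $s' : X_1 \to X_{\overline{b}} \ot X_b$, and
$$\ev\bigl( (1 \ot {s'}^*)(s \ot 1) \bigr) = (1 \bu {\si'}^*) \, \phi_{e_b,e_{\overline{b}},e_b} \, (\si \bu 1) \; .$$
Apply the proof of Proposition \ref{prop.pentagon} to $e_b \ot e_{\overline{b}} \ot e_b \ot e_1$. The tuples of lattices are of the form $(\La,\La',\La,\La',\La')$ and form a single $G$-orbit. So by \eqref{eq.claim}, $\phi_{e_b,e_{\overline{b}},e_b}$ is a positive multiple of $p'p$. The above expression is thus a positive multiple of $(1 \ot {\si'}^*)(\si \ot 1)$. This is nonzero, because $e_b$ and $e_{\overline{b}}$ are conjugate irreducible objects of $\cC(G \actson I)$.

After rescaling $s$, we get that $(1 \ot {s'}^*)(s \ot 1) = 1$. The scalar $\zeta = ({s'}^* \ot 1)(1 \ot s)$ then satisfies ${s'}^*(\zeta \ot 1) = {s'}^*$, so that $\zeta = 1$. Both conjugate equations hold. Finally, by 2 and Lemma \ref{lem.fusion}, $X_b \ot X_{\overline{b}}$ is the direct sum of $n(b)$ objects $X_h$ with $h \in Q$, and these are invertible.
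\end{proof}

\begin{definition}
We denote by $\cCtil$ the full subcategory of $\cE$ generated by the $X_b$ under tensor products, direct sums and subobjects. By Lemma \ref{lem.generators}, $\cCtil$ is a unitary tensor category.
\end{definition}

We determine its irreducible objects using the greedy normal form for chains of lattices.

\begin{lemma}\label{lem.normal-form}
The functor $\ev$ induces a bijection from $\Irr \cCtil$ onto $\{e_\ga \mid \ga \in K \backslash G / K\}$. So $\ev : \cCtil \to \cM$ is an equivalence of C$^*$-categories.
\end{lemma}
\begin{proof}
Call a type $[x,y]$ \emph{descending} if $\varpi \La_x \subset \La_y \subset \La_x$, and define its \emph{degree} as $\dim \La_x/\La_y$. Put $z = [x,\varpi x]$. By Lemma \ref{lem.generators}.2, $X_z$ is invertible and, for short $[x,y]$, both $X_z \ot X_{[x,y]}$ and $X_{[x,y]} \ot X_z$ are isomorphic with $X_{[x,\varpi y]}$. So every irreducible object of $\cCtil$ is contained in some $X_z^{-m} \ot X_w$. Here, $m \in \Z$, $w = (b_1,\ldots,b_n)$ is a word of descending types and $X_w = X_{b_1} \ot \cdots \ot X_{b_n}$.

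Realize $w$ by a path $x_0,\ldots,x_n$ with $b_i = [x_{i-1},x_i]$, and denote its lattices by $\La_i$. We call $w$ \emph{normal} if $\La_i = \La_{i+1} + \varpi \La_{i-1}$ for $0 < i < n$. The condition at $i$ only depends on $b_i$ and $b_{i+1}$.

\emph{We may take $w$ normal.} Assume that $\La' = \La_{i+1} + \varpi \La_{i-1}$ is strictly contained in $\La_i$, and choose a frame $y$ of $\La'$. The types $c = [x_i,y]$ and $c' = [y,x_{i+1}]$ are descending, and the pairs $(c,c')$ and $(b_i,c)$ are flat. By Lemma \ref{lem.generators}.2, we have $X_{b_{i+1}} \subset X_c \ot X_{c'}$, while $X_{b_i} \ot X_c$ is a direct sum of objects $X_{b}$ with $b$ descending and $\deg b > \deg b_i$. So $X_w$ is contained in a direct sum of objects $X_{w'}$, where $w'$ has length $n$ and a lexicographically larger sequence of degrees. Since degrees are at most $N$, this process terminates.

\emph{If $w$ is normal, then $\ev(X_w) \cong e_{[x_0,x_n]}$.} For $0 < i \leq j < n$, normality gives $\La_j + \varpi \La_{i-1} = \La_{j+1} + \varpi \La_{i-1}$. So $\La_i = \La_n + \varpi \La_{i-1}$, and therefore
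\begin{equation}\label{eq.normal}
\La_i = \La_n + \varpi^i \La_0 \quad\text{for $0 \leq i \leq n$.}
\end{equation}
Choose a basis with $\lambda(\La_0) = 0$ and $\lambda(\La_n) = \mu$. Then $\lambda_j(\La_i) = \min(\mu_j,i)$, so that every difference $\lambda_j(\La_i) - \lambda_l(\La_i)$ is monotone in $i$. It follows that $R(\La_{n-1}) \setminus R(\La_n) \subset R(\La_0)$. By Lemma \ref{lem.roots}.2, we get that $K_{x_{n-1}} x_n = K_{x_0 x_{n-1}} x_n$. By Lemma \ref{lem.fusion}, this gives $e_{[x_0,x_{n-1}]} \bu e_{b_n} \cong e_{[x_0,x_n]}$. The statement follows by induction on $n$.

By Lemma \ref{lem.generators}.1, the irreducible objects of $\cCtil$ are thus the $X_z^{-m} \ot X_w$ with $w$ normal, and $\ev$ maps such an object to $e_{[x_0,\varpi^{-m} x_n]}$. Every type arises in this way, because \eqref{eq.normal} defines a normal path whenever $\varpi^n \La_0 \subset \La_n \subset \La_0$.

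\emph{Injectivity.} Assume that $X_z^{-m} \ot X_w$ and $X_z^{-m'} \ot X_{w'}$ have isomorphic images. A normal word remains normal if we put $z$ in front of it or $1$ behind it. So we may assume that $m = m'$ and that $w$ and $w'$ have the same length. We can then realize them by paths with the same endpoints. By \eqref{eq.normal}, these paths have the same lattices. So $x'_i = x_i h_i$ with $h_i \in Q$ and $h_0 = h_n = 1$. By Lemma \ref{lem.generators}.2, we have $X_{b'_i} \cong X_{h_{i-1}}^{-1} \ot X_{b_i} \ot X_{h_i}$. Thus, $X_{w'} \cong X_w$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Denote by $X_\ga$ the irreducible object of $\cCtil$ with $\ev(X_\ga) \cong e_\ga$. By Lemma \ref{lem.normal-form}, $X_\ga \mapsto \tau_\ga$ is a unital linear bijection of the fusion algebra onto $\cH(G,K)$. By Lemma \ref{lem.fusion}.2, it intertwines right multiplication by $X_b$ and by $\tau_b$, for all short $b$. Every $X_\ga$ is a product of such $X_b$, so that the map is multiplicative. It preserves the involution by Lemma \ref{lem.generators}.3. The character $\tau_\ga \mapsto n(\ga)^{1/2}$, given by integration over $G$, agrees with $d$ on the $X_b$ and hence everywhere. This proves the theorem for $\GL_N(F)$.

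Put $G^1 = \SL_N(F) K = \{g \in G \mid \det g \in 1 + \varpi\fo\}$. For all $x,y \in I$, the group $K_{xy}$ contains the diagonal matrices with entries in $1+\varpi\fo$ in a suitable basis, so that $G^1 = \SL_N(F) K_{xy}$. Therefore $G^1$ and $\SL_N(F)$ have the same orbits on $G^1/K \times G^1/K$. This identifies $\cH(G^1,K)$ with $\cH(\SL_N(F),K \cap \SL_N(F))$, together with their bases. We define $\cC_N(F)$ as the full subcategory of $\cCtil$ spanned by the $X_\ga$ with $\ga \subset G^1$.
\end{proof}

\section{Property (T) and comparison with known categories}\label{sec.rigid}

We identify the fusion algebra of $\cC_N(F)$ with $\cH = \cH(G^1,K)$ and denote by $\eps : \cH \to \C$ the character given by the dimension. For a compact group $K \subset L \subset G^1$, we denote by $p_L \in \cH$ the projection given by the Haar probability measure of $L$.

The affine Tits system of $\SL_N(F)$ extends to $G^1$. We denote by $B \supset K$ the Iwahori subgroup and by $(W,S)$ the Coxeter system, which is of type $\widetilde{A}_{N-1}$. For $J \subsetneq S$, we have the compact subgroup $P_J = B W_J B$.

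\begin{lemma}\label{lem.morita}
Let $\cC'$ be Morita equivalent with $\cC_N(F)$.
\begin{enumerate}
\item The set $\Irr \cC'$ is infinite. The function $d$ tends to infinity on $\Irr \cC'$ and takes values in finitely many cosets of $q^{\Z/2}$.
\item Every amenable full tensor subcategory of $\cC'$ is a fusion category.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a nonzero $1$-cell $Y$ between the two corners and put $D = d(Y)^2$. For $X \in \Irr \cC'$, consider $Z = Y \ot X \ot \overline{Y} \in \cC_N(F)$. By Frobenius reciprocity, $X_\ga \subset Z$ iff $X \subset \overline{Y} \ot X_\ga \ot Y$. This relates every $X$ to a finite nonempty set of $\ga$, and conversely. For related $X$ and $\ga$, we have $D^{-1} \leq d(X_\ga)/d(X) \leq D$.

1.\ By \eqref{eq.n}, $d(X_\ga) \to \infty$ when $\ga \to \infty$ in $K \backslash G^1/K$. This gives the first two statements. The number $D \, d(X) = d(Z)$ is a sum of at most $D^2$ powers of $q^{1/2}$, whose ratios are at most $D^2$. This gives the third.

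2.\ Denote by $\|X\| = \lim_n \mult(1,(X \ot \overline{X})^{\ot n})^{1/2n}$ the norm of $X$ in the regular representation of the fusion algebra. In an amenable category, $\|X\| = d(X)$ for all $X$, see \cite[Section 2.7]{NT13}. So it suffices to prove that $\|X\|/d(X) \to 0$ on $\Irr \cC'$.

First consider $\cC_N(F)$. The element $d(X_\ga)^{-1} X_\ga$ is the uniform probability measure on a double coset of some $g \in \SL_N(F)$. It is dominated by a fixed multiple of the uniform probability measure on $\SL_N(\fo) g \SL_N(\fo)$. The norm of the latter on $L^2(\SL_N(F))$ is the value at $g$ of the Harish-Chandra function, which vanishes at infinity, see \cite{Mac71}. So $\|X_\ga\|/d(X_\ga) \to 0$.

In general, $(Z \ot \overline{Z})^{\ot n}$ contains $Y \ot (X \ot \overline{X})^{\ot n} \ot \overline{Y}$. Therefore,
$$\|X\| \leq \|Z\| \leq D \, d(X) \, \max_{X_\ga \subset Z} \frac{\|X_\ga\|}{d(X_\ga)} \; ,$$
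and the maximum tends to $0$ as $X \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rigid}]
1.\ Property~(T) means that every admissible representation of the fusion algebra with almost invariant vectors has a nonzero invariant vector, see \cite{PV15,NY16}. We prove this for all $*$-representations of $\cH$.

Write $p_s = p_{P_{\{s\}}}$, $p_{st} = p_{P_{\{s,t\}}}$, $r_s = 1 - p_s$ and $\Delta = \sum_{s \in S} r_s$. The Coxeter graph is a cycle of length $N$. If $s \neq t$ are not joined, then $r_s$ and $r_t$ commute, so that $r_s r_t \geq 0$. If they are joined, then $P_{\{s,t\}}/B$ is the set of flags of a projective plane of order $q$. Since two distinct points lie on exactly one line,
$$p_s p_t p_s = c^2 p_s + (1-c^2) p_{st} \quad\text{with}\quad c = \frac{\sqrt{q}}{q+1} < \frac{1}{2} \; .$$
So $\|(p_s - p_{st})(p_t - p_{st})\| \leq c$, and the spectrum of $r_s + r_t$ lies in $\{0\} \cup [1-c,2]$. This means that $r_s r_t + r_t r_s \geq -c(r_s + r_t)$. Summing over all pairs, we get that $\Delta^2 \geq (1-2c) \Delta$.

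Since $\eps(\Delta) = 0$, a representation with almost invariant vectors thus contains a unit vector $\xi$ with $p_s \xi = \xi$ for all $s$. Then also $p_B \xi = \xi$. The algebra $p_B \cH p_B$ is generated by $p_B$ and the $p_s$, so that it acts on $\xi$ by $\eps$. For $f \in \cH$ with $\eps(f) = 0$, we find that $\|f \xi\|^2 = \langle p_B f^* f p_B \xi, \xi \rangle = 0$. So $\xi$ is invariant.

2.\ By Theorem \ref{thm.main}, the full tensor subcategories correspond to the groups $K \subset L \subset G^1$. By a theorem of Tits, see \cite{Pra82}, every proper open subgroup of $\SL_N(F)$ is compact. So if $L \neq G^1$, then $L = (L \cap \SL_N(F))K$ is compact.

3.\ By Lemma \ref{lem.morita}.1, the dimensions of the irreducible objects must be unbounded. This excludes the twisted graded Hilbert spaces, as well as $\cC(H \actson H/L)$ with $L$ finite. If $L$ is infinite, the bundles supported on the diagonal form the infinite amenable subcategory $\Rep L$. This is excluded by Lemma \ref{lem.morita}.2.

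Finally, in a Drinfeld--Jimbo deformation, the representation with highest weight $2n\rho$ has quantum dimension
$$d_n = \prod_{\al > 0} \frac{[(2n+1)(\rho,\al)]}{[(\rho,\al)]} \; ,$$
where $[x]$ is proportional to $\sinh(\kappa x)$ for some $\kappa > 0$, or to $x$. Since $[x]$ is increasing and strictly log-concave, the ratios $d_{n+1}/d_n$ take infinitely many values in $[1,d_1]$. This contradicts Lemma \ref{lem.morita}.1.
\end{proof}

\section{Fiber functors and a discrete quantum group with property (T)}\label{sec.fiber}

Write $\cC = \cC_N(F)$. For $Z \subset W$, we denote by $\cC(Z)$ the full subcategory spanned by the $X_\ga$ with $\ga \subset BZB$. For $J \subsetneq S$, we get the fusion category $\cC_J = \cC(W_J)$. We denote by $\Hilb$ the category of finite dimensional Hilbert spaces, and by $\Hilb_P$ the category of those graded by a set or group $P$. Recall that a unitary fiber functor is the same thing as a right module C$^*$-category structure on $\Hilb$. All module categories and module functors below are unitary.

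\subsection{Gluing fiber functors along the Bruhat decomposition}

\begin{proposition}\label{prop.glue}
Assume that for every $J \subsetneq S$, we are given a unitary fiber functor $\Psi_J$ on $\cC_J$, such that $\Psi_J$ is the restriction of $\Psi_{J'}$ whenever $J \subset J'$. Then $\cC$ admits a unitary fiber functor whose restriction to each $\cC_J$ is isomorphic with $\Psi_J$.
\end{proposition}
\begin{proof}
A \emph{cell} is a coset $R = w W_J$ with $J \subsetneq S$. For such a cell, $\cC(R)$ is a right $\cC_J$-module category. For $Z \subset W$, we define the $*$-category $\cF(Z)$ as follows. An object is a $*$-functor $\Phi : \cC(Z) \to \Hilb$, specified by its values on the irreducible objects, together with a module functor structure from $\cC(R)$ to $(\Hilb,\Psi_J)$ for every cell $R = wW_J$ contained in $Z$. We require that these structures are compatible with inclusions of cells. The morphisms are the natural transformations that respect all these module structures.

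We call an inclusion $Z' \subset Z$ of finite sets \emph{good} if the restriction $\cF(Z) \to \cF(Z')$ is an equivalence. Since module structures can be transported along unitaries, the restriction is then surjective on objects.

\emph{Step 1: if $u$ is the shortest element of a cell $R = uW_J$, then $\{u\} \subset R$ is good.} Here, $\cF(R)$ is the category of $\cC_J$-module functors $\cC(R) \to \Hilb$. Let $M$ be the direct sum of the irreducible objects of $\cC(\{u\})$. Every object of $\cC(R)$ is contained in some $M \ot X$ with $X \in \cC_J$. So a module functor amounts to a Hilbert space $H = \Phi(M)$ and linear maps
$$\Mor(M \ot X, M \ot X') \to B(H \ot \Psi_J(X), H \ot \Psi_J(X'))$$
that respect identities, composition, adjoints and tensoring on the right. By Frobenius reciprocity, this is the same as a unital $*$-representation on $H$ of the $*$-algebra
$$\bigoplus_{X \in \Irr \cC_J} \overline{\Psi_J(X)} \ot \Mor(M, M \ot X)$$
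that is associated with a module category and a generator in \cite{DY13,Nes14}. Morphisms correspond to intertwiners. The same description holds for $\cF(\{u\})$, with $\cC_\emptyset$ instead of $\cC_J$. For $v \in W_J$, we have $BuB \cdot BvB = BuvB$. So $\Mor(M,M \ot X) = \{0\}$ for irreducible $X \in \cC_J$ outside $\cC_\emptyset$. The two algebras thus coincide.

\emph{Step 2.} Let $Z_0 \subset W$ be finite, nonempty and closed under taking prefixes of reduced words. Let $u \in W$ satisfy $\ell(uv) = \ell(u) + \ell(v)$ for all $v \in Z_0$, and put $Z = uZ_0$. We prove by induction on $|Z|$ that $\{u\} \subset Z$ is good.

Assume that $|Z| > 1$. Take $v \in Z_0$ of maximal length and put $w = uv$. Define $J = \{s \in S \mid \ell(vs) < \ell(v)\}$. Then $J$ is a nonempty proper subset of $S$, and $v$ is the longest element of $vW_J$. All elements of $vW_J$ are prefixes of $v$. So the cell $R = wW_J$ is contained in $Z$. By the maximality of $\ell(v)$, every cell in $Z$ that contains $w$ is contained in $R$. Therefore, we have the strict fiber product
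\begin{equation}\label{eq.fiber-product}
\cF(Z) = \cF(Z \setminus \{w\}) \times_{\cF(R \setminus \{w\})} \cF(R) \; .
\end{equation}
Let $u'$ be the shortest element of $R$. The inclusion $\{u'\} \subset R$ is good by Step 1, and $\{u'\} \subset R \setminus \{w\}$ is good by the induction hypothesis. So $R \setminus \{w\} \subset R$ is good. Being fully faithful and surjective on objects is preserved under strict pullbacks. So by \eqref{eq.fiber-product}, $Z \setminus \{w\} \subset Z$ is good. Applying the induction hypothesis to $Z \setminus \{w\}$ concludes this step.

\emph{Step 3.} By Step 2 with $u = e$, the inclusions between balls in $W$ are good. Every cell lies in a ball, so that $\cF(W)$ is the inverse limit of the corresponding categories. It follows that $\cF(W) \to \cF(\{e\}) \cong \Hilb$ is an equivalence.

All module structures in the definition of $\cF(W)$ concern tensoring on the right. So the formula $\Phi \cdot X = \Phi(X \ot -)$ turns $\cF(W)$ into a right $\cC$-module C$^*$-category. Since $\cF(W) \cong \Hilb$, this is a unitary fiber functor on $\cC$. The restriction $\cF(W) \to \cF(W_J) \cong (\Hilb,\Psi_J)$ is an equivalence of $\cC_J$-module categories. This proves the last statement.
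\end{proof}

\subsection{\boldmath Fiber functors on the parahoric subcategories of $\cC_3(\Q_2)$}

For a short type $b = [x,y]$, define the subgroup $U_b = \{h \in Q \mid yh \in K_x y\}$ of $Q$. By Lemma \ref{lem.roots}.2, it is elementary abelian of order $n(b)$.

\begin{lemma}\label{lem.untwisted}
The objects $X_h$, $h \in Q$, span a copy of $\Hilb_Q$ with trivial $3$-cocycle. If $b$ is short and $U_b \subset P \subset Q$ is a subgroup, the right $\Hilb_P$-module category generated by $X_b$ is $\Hilb_{U_b \backslash P}$, with trivial $2$-cocycle on $U_b$.
\end{lemma}
\begin{proof}
Since $\chi_{xy}$ does not depend on the frames, $M \bu e_h = M \ot e_h$ for all $M \in \cM$, and $\phi_{M,e_h,e_{h'}}$ is the identity. The obvious isomorphisms $e_h \ot e_{h'} \cong e_{hh'}$ are associative. So the same holds for the induced isomorphisms $X_h \ot X_{h'} \cong X_{hh'}$, and $\ev$ is an equivalence of right $\Hilb_Q$-module categories.

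The stabilizer of the isomorphism class of $e_b$ is $U_b$. The right hand side of \eqref{eq.chi} defines a character on all of $K_x$. So we can realize $e_b$ in such a way that $e_b(x,y)$ is a line that only depends on $x$. For $h \in U_b$, we then have $(e_b \ot e_h)(x,y) = e_b(x,yh^{-1}) = e_b(x,y)$. These identifications are compatible with the product in $U_b$.
\end{proof}

\begin{proposition}\label{prop.local}
If $N = 3$ and $q = 2$, there exist fiber functors $\Psi_J$ satisfying the assumptions of Proposition \ref{prop.glue}.
\end{proposition}
\begin{proof}
Let $\La_0 = \fo^3 \supset \La_1 \supset \La_2 \supset \varpi \La_0$ be the chamber fixed by $B$. Choose frames $x_0,x_1,x_2$, with $x_0$ the standard one. For a nonempty $\si \subset \{0,1,2\}$, put $G_\si = \bigcap_{i \in \si} G_{\La_i}$. Since $q = 2$, we have $\fo^\times = 1 + \varpi\fo$. So the groups $G_\si$ are precisely the groups $P_J$.

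For $j,l \in \{0,1,2\}$, let $\cD_\si^{jl} \subset \cCtil$ be spanned by the $X_{[x_j,g x_l]}$ with $g \in G_\si$. Every $G_\si$ contains the three groups $K_{x_l}$. So the $\cD_\si^{jl}$ form a connected unitary $2$-category $\cD_\si$, with three $0$-cells and finitely many irreducible $1$-cells. The corners $\cD_\si^{00}$ are the categories $\cC_J$.

A right $\cD_\si$-module category $\cN$ has three components $\cN^j$. We use the following standard fact of Morita theory, see \cite[Section 7.12]{EGNO15} and \cite{NY18}. For each $i$, the map $\cN \mapsto \cN^i$ is an equivalence between the $2$-categories of $\cD_\si$-modules and of $\cD_\si^{ii}$-modules, and $\cN^j$ is equivalent with the category of $\cD_\si^{ii}$-module functors from $\cD_\si^{ji}$ to $\cN^i$.

Let $i \in \si$. Then $\cD_\si^{ii} = \Hilb_P$, where $P \subset Q$ is the parabolic subgroup $G_\si / K_{x_i}$. The fiber functors on $\Hilb_P$ are classified by $\be \in H^2(P,\T)$. For $j \neq i$, the module category $\cD_\si^{ji}$ is generated by $X_b$ with $b = [x_j,x_i]$, and $U_b$ is a Klein four group. By Lemma \ref{lem.untwisted}, the $j$-component of the $\cD_\si$-module given by $\be$ is the category of projective representations of $U_b$ with cocycle $\be$. We conclude that
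\begin{equation}\label{eq.rank}
\text{this component is equivalent with $\Hilb$ iff the restriction of $\be$ to $U_b$ is nontrivial.}
\end{equation}

\emph{Vertices.} We have $Q = \GL_3(\F_2) \cong \PSL_2(\F_7)$. Let $\al \in H^2(Q,\T)$ be the class given by $\SL_2(\F_7)$. This group has a unique involution. So the preimage of any Klein four subgroup of $Q$ is a quaternion group, and $\al$ is nontrivial on every such subgroup. Let $\cN_i$ be the $\cD_{\{i\}}$-module whose $i$-component is given by $\al$. By \eqref{eq.rank}, all three components of $\cN_i$ are equivalent with $\Hilb$. In particular, $\cN_i^0$ defines a fiber functor $\Psi_i$ on $\cD_{\{i\}}^{00}$.

\emph{Edges.} Let $\si = \{i,j\}$. Then $P \cong S_4$, so that $H^2(P,\T) \cong \Z/2\Z$. Restrict $\cN_i$ and $\cN_j$ to $\cD_\si$. Their $i$-components are equivalent with $\Hilb$, so that each is given by a class in $H^2(P,\T)$. Their $j$-components are also equivalent with $\Hilb$. So by \eqref{eq.rank}, both classes are nontrivial, and the two restrictions are equivalent. Taking $0$-components, we find unitary monoidal isomorphisms $\eta_{ij} : \Psi_i \to \Psi_j$ over $\cD_{\{i,j\}}^{00}$, for $ij = 01, 12, 20$.

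\emph{The face.} The corner $\cD_{\{0,1,2\}}^{00} = \cC_\emptyset$ equals $\Hilb_D$, where $D \subset Q$ is the unitriangular group of order $8$. Over this category, $\eta_{20} \eta_{12} \eta_{01}$ is a monoidal automorphism of $\Psi_0$, i.e.\ a character of $D$. We are free to multiply $\eta_{01}$ and $\eta_{20}$ by characters of the two maximal parabolic subgroups of $Q$ containing $D$. Each of these maps onto $\GL_2(\F_2) \cong S_3$ and thus has a sign character. On $D$, the two sign characters are given by the two entries next to the diagonal. So they generate the group of characters of $D$, and we may assume that $\eta_{20} \eta_{12} \eta_{01} = 1$.

We now transport the monoidal structures. Using $\eta_{01}$, we replace $\Psi_1$ by an isomorphic functor that equals $\Psi_0$ on $\cD_{\{0,1\}}^{00}$. Using $\eta_{20}$ and $\eta_{12}$, we replace $\Psi_2$ by an isomorphic functor that equals $\Psi_0$ on $\cD_{\{0,2\}}^{00}$ and equals the new $\Psi_1$ on $\cD_{\{1,2\}}^{00}$. These two prescriptions agree on $\cC_\emptyset$ because $\eta_{20} \eta_{12} \eta_{01} = 1$. The three functors and their restrictions form the required family.
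\end{proof}

\subsection{Proof of Theorem \ref{thm.quantum-group}}

\begin{proof}[Proof of Theorem \ref{thm.quantum-group}]
By Propositions \ref{prop.glue} and \ref{prop.local}, $\cC_3(F)$ has a unitary fiber functor. Woronowicz' Tannaka--Krein theorem, see \cite[Section 2.3]{NT13}, provides $\bG$. The fusion categories $\cD_{\{i\}}^{00}$, with their fiber functors $\Psi_i$, define finite dimensional Hopf $*$-subalgebras $\cO_i \subset \cO(\bG)$. Any two of the groups $G_{\La_i}$ generate $G^1$. So any two of the $\cO_i$ generate $\cO(\bG)$. The antipode is involutive on each $\cO_i$, so that $\bG$ is of Kac type. The irreducible representations therefore have dimension $n(\ga)^{1/2}$. By \eqref{eq.n}, this equals $2^{\max \lambda - \min \lambda}$.

1.\ For $\bG$ of Kac type, property~(T) of $\bGhat$ is equivalent with property~(T) of $\Rep \bG$, by \cite[Proposition 6.3]{PV15} and \cite{Ara18}; see also \cite[Section 5]{VV19}. So Theorem \ref{thm.rigid}.1 applies.

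2.\ The first statement is Theorem \ref{thm.rigid}.2. Let $A$ be a proper normal Hopf $*$-subalgebra of $\cO = \cO(\bG)$. It is finite dimensional and corresponds to a compact group $K \subset L \subset G^1$. Embed $\cH$ into $\cO$ by taking characters. Then $p_L$ is the normalized integral of $A$, so that the augmentation ideal of $A$ is $A^+ = (1-p_L)A = A(1-p_L)$. Normality gives $A^+ \cO = \cO A^+$, i.e.\ $(1-p_L)\cO = \cO(1-p_L)$. So $p_L$ is central, and $LgK = KgL$ for all $g \in G^1$.

Fix $l \in L$ and a line $\ell \subset F^3$. In a basis whose first vector spans $\ell$, put $g_n = \operatorname{diag}(\varpi^{-2n},\varpi^n,\varpi^n)$. Write $l g_n = k_n g_n l_n$ with $k_n \in K$ and $l_n \in L$. The $21$- and $31$-entries of $k_n^{-1} l = g_n l_n g_n^{-1}$ tend to $0$. Passing to a limit point of $(k_n)$, we get that $l \ell \in K \ell$. So $l$ preserves every fiber of the reduction map $\mathbb{P}^2(F) \to \mathbb{P}^2(\F_2)$.

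Write $l = k \operatorname{diag}(\varpi^{\mu_1},\varpi^{\mu_2},\varpi^{\mu_3}) k'$ with $k,k' \in \GL_3(\fo)$ and with $\mu_1 \leq \mu_2 \leq \mu_3$ of sum zero. If $\mu_1 < \mu_3$, the diagonal matrix sends $[1:0:0]$ and $[1:0:1]$ into the same fiber, which is impossible. So $l \in \GL_3(\fo)$. Since $l$ acts trivially on $\mathbb{P}^2(\F_2)$, we get that $l \in K$. Thus $L = K$ and $A = \C 1$.

3.\ Let $\pi : \cO(\bG) \to \C[\Gamma]$ be a Hopf $*$-algebra homomorphism. Up to reversing the tensor product, the category of $\cO_i$-modules is the category of module endofunctors of $\cN_i^0$. By Morita theory, this equals the category of module endofunctors of $\cN_i^i$ over $\Hilb_Q$, which is $\Rep Q$. Since $Q$ is simple, $\Rep Q$ has no nontrivial proper full tensor subcategory. So the restriction of $\pi$ to $\cO_i$ is either injective or given by the counit.

For $i = 1,2$, the group $G_{\La_i}$ does not fix $\La_0$. So $\cO_i$ has an irreducible corepresentation of dimension greater than $1$, and it does not embed into $\C[\Gamma]$. Since $\cO_1$ and $\cO_2$ generate $\cO(\bG)$, the conclusion follows.
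\end{proof}

\subsection{Remarks}

\begin{remark}
The last proof shows that the three Hopf algebras $\cO_i$ are Drinfeld twists of the group algebra of $\GL_3(\F_2)$. Twists of finite simple groups go back to \cite{Nik98}. In $\GL_3(\F_2)$, the dihedral group $D$ lies in two copies of $S_4$, and these correspond to its two Klein four subgroups. Our triangle has three edges of this kind over $\Hilb_D$. This should be compared with the triality in the Brauer--Picard group of $\Hilb_D$ that was found in \cite{NR14}.
\end{remark}

\begin{remark}\label{rem.manin}
The following heuristic led to the construction and plays no role in the proofs. For $F = \F_q((t))$, the Lie algebra of $K$ is Lagrangian for the invariant form $\operatorname{Res} \tr(ab) \, t^{-2} dt$ on $M_N(F)$. This is the meaning of \eqref{eq.self-dual}. So $(G,K)$ integrates a Manin pair, just as $(\SL_N(\C),\SU(N))$ does. The sets $\ga/K$ are the analogues of the dressing orbits, and $d(X_\ga) = |\ga/K|^{1/2}$ is the analogue of Kirillov's dimension formula.

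This suggests that there are similar categories for other reductive groups and for deeper congruence subgroups. We have not constructed these. We also have not determined for which other pairs $(N,q)$ the category $\cC_N(F)$ admits a fiber functor.
\end{remark}

\end{document}
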